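\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ci}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Homeo}{\operatorname{Homeo}}

\begin{document}

\begin{center}
\large{TOPOLOGICAL RIGIDITY OF\\ HYPERBOLIC GRAPHS OF SURFACE GROUPS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be a word hyperbolic group which splits as a finite graph of closed surface groups, with edge groups of finite index, and whose Bass--Serre tree has more than two ends. We prove that $G$ has finite index in the group of all homeomorphisms of its Gromov boundary. Hence the topology of $\partial G$ determines $G$ among all hyperbolic groups, up to finite index and finite kernel. This applies to every hyperbolic extension of a closed surface group by a nonabelian free group, where it strengthens the quasi-isometric rigidity theorem of Farb and Mosher. It also applies to Min's groups, which are not commensurate to such extensions.
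\end{abstract}

\tableofcontents

\section{Introduction}

By Thurston's work, a pseudo-Anosov homeomorphism of a closed surface gives a hyperbolic surface-by-cyclic group. Mosher \cite{Mosher} used the combination theorem of Bestvina and Feighn \cite{BF} to show that high powers of several independent pseudo-Anosov homeomorphisms give a hyperbolic surface-by-free group. Min \cite{Min} allowed the surfaces to be attached by covering maps, and found hyperbolic groups which are neither commensurate nor quasi-isometric to any of Mosher's. In this paper we show that the groups of Mosher and Min are classified, up to commensurability, by the homeomorphism type of the Gromov boundary.

A \emph{graph of surfaces} $S\Gamma$ has a finite connected underlying graph $\Gamma$. Every vertex and every edge carries a closed hyperbolic surface or $2$-orbifold, and the surface of an edge is attached to the surfaces at its two ends by finite covering maps. The covering maps need not be local isometries, so any regluing homeomorphism can be absorbed into them. The group $G=\pi_1(S\Gamma)$ acts on a locally finite Bass--Serre tree $T$. We call $S\Gamma$ \emph{hyperbolic} if $G$ is word hyperbolic, and \emph{bushy} if $T$ has at least three ends.

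Suppose that $S\Gamma$ is hyperbolic but not bushy. Then either $T$ is finite and $\partial G$ is a circle, or $T$ has two ends and $\partial G$ is a $2$-sphere. In these cases the boundary has a huge homeomorphism group. Our main theorem says that in every other case it has as few homeomorphisms as possible.

\begin{theorem}\label{main}
Let $G$ be the fundamental group of a bushy hyperbolic graph of surfaces. Then $G$ acts faithfully on $\partial G$, and has finite index in $\Homeo(\partial G)$.
\end{theorem}

There is no hypothesis on the gluing maps other than the hyperbolicity of $G$. The homeomorphisms are not assumed to be equivariant, quasisymmetric, or regular in any other way.

The closest earlier result is due to Farb and Mosher \cite{FM}. They proved that a hyperbolic extension of a closed surface group by a nonabelian free group has finite index in its quasi-isometry group, and is quasi-isometrically rigid. Quasi-isometries correspond to the quasisymmetric homeomorphisms of the boundary, so Theorem \ref{main} removes both the metric hypothesis and the normality of the surface group. As far as we know, it is new even for Mosher's groups. For general bushy graphs of surfaces, Mosher, Sageev and Whyte \cite{MSW} showed that a quasi-isometric group has a splitting of a similar kind, which does not determine its commensurability class. Hyperbolic groups which contain every homeomorphism of their boundary were first found by Kapovich and Kleiner \cite{KK}, who called them \emph{topologically rigid}. Their examples were built for the purpose, so that the boundary contains a recognizable pattern of embedded $2$-spheres. The boundaries considered here contain no $2$-sphere at all (Theorem \ref{embed}).

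Here is the idea of the proof. All the surfaces share one circle at infinity $\Ci$, and the Cannon--Thurston map $\kappa:\Ci\to\partial G$ is a space-filling curve. It collapses one lamination for each end of $T$. The main step is to recover this curve from the topology of $\partial G$. We remove two nearby points from $\partial G$, and ask whether a circle-valued function on the complement can be essential far away from them. When $T$ has three ends, the answer tells us whether $\kappa$ visits the two points at nearby times. It follows that every homeomorphism of $\partial G$ lifts to $\Ci$. The lifts permute the laminations, and three laminations are enough to make the normalized lifts equicontinuous. Finally the group of lifts is totally disconnected, and this forces it to be discrete.

The use of three laminations to obtain compactness is related to Baik's characterization of Fuchsian groups \cite{Baik}. There the laminations are invariant and the group is assumed to be discrete. Here they move in a Cantor family, and discreteness is what must be proved.

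We give three applications, with $G$ as in Theorem \ref{main}.

First: a hyperbolic group whose boundary is homeomorphic to $\partial G$ is commensurate to $G$ modulo a finite normal subgroup. So is any finitely generated group quasi-isometric to $G$. The abstract commensurator of $G$, the quasi-isometry group of $G$ and $\Homeo(\partial G)$ all coincide.

Second: a continuous injection between the boundaries of two such groups is onto, and is therefore induced by an isomorphism between finite index subgroups.

Third: the boundary of Min's example is not homeomorphic to the boundary of any hyperbolic surface-by-free group, and Mosher's groups have infinitely many different boundaries.

\emph{Problems.} Does every homeomorphism between connected open subsets of $\partial G$ extend to $\partial G$? Which hyperbolic groups with a commensurated surface subgroup satisfy the conclusion of Theorem \ref{main}, when the coset graph is not quasi-isometric to a tree?

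\section{Preliminaries}

Until the end of Section 4, $S\Gamma$ is a bushy hyperbolic graph of surfaces, $G=\pi_1(S\Gamma)$, and $Z=\partial G$. A bound is \emph{uniform} if it depends only on the space $X$ defined below.

\bigskip
\noindent\textbf{The tree of planes} (See \cite{SW} and \cite{BH}.)

Take the covering maps to be smooth, and let $X$ be the universal cover of the total space of $S\Gamma$, in the orbifold sense, with an invariant length metric $d$. The action of $G$ on $X$ is proper and cocompact, so $X$ is hyperbolic and $\partial X=Z$. There is an equivariant Lipschitz projection $X\to T$. Over a vertex $v$ lies a hyperbolic plane $(X_v,d_v)$, on which the stabilizer $G_v$ acts faithfully as a discrete cocompact group of isometries. The inclusions $X_v\to X$ are uniformly Lipschitz and uniformly proper.

An edge from $v$ to $w$ gives a uniform quasi-isometry $f_{vw}:X_v\to X_w$, which moves points a uniformly bounded distance in $X$. Composing along paths in $T$ defines $f_{vw}$ for all $v,w$. The boundary values of these maps identify all the circles $\partial X_v$ with a single circle $\Ci$, on which $G$ acts by homeomorphisms. We fix a round metric and an orientation on $\Ci$.

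The space of ends $\partial T$ is compact and totally disconnected. A \emph{branch} at a vertex $v$ is the set of ends of a component of $T-\{v\}$. There are finitely many branches at $v$, and they are open and closed in $\partial T$. Any three distinct ends lie in distinct branches at some vertex.

\bigskip
\noindent\textbf{Facts about hyperbolic spaces} (See \cite{BH} and \cite{Bowditch}.)

Let $\Theta$ be the space of triples of distinct points of $\Ci$. For $\tau\in\Theta$, let $\tau_v\in X_v$ be the center of the ideal triangle with vertices $\tau$. The map $\tau\mapsto\tau_v$ is continuous and proper, so $G_v$ acts cocompactly on $\Theta$. For adjacent $v,w$, the point $f_{vw}(\tau_v)$ is uniformly close to $\tau_w$. Thus $v\mapsto\tau_v$ is a uniformly Lipschitz section of the projection, and hence a uniform quasi-isometric embedding. Write $\tau_\xi\in Z$ for its boundary value at $\xi\in\partial T$.

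\medskip
\emph{Fact 1.} The map $(\tau,\xi)\mapsto\tau_\xi$ is continuous. If $\tau_\xi=\sigma_\eta$, then $\xi=\eta$, and $d_v(\tau_v,\sigma_v)\le M$ for all $v$ far enough along a ray to $\xi$. The constant $M$ is uniform.

Indeed, uniform quasigeodesic rays which converge pointwise have converging endpoints. Two such rays with the same endpoint are eventually uniformly close. Projecting to $T$ then gives $\xi=\eta$ and a bound on $d(\tau_v,\sigma_v)$, and uniform properness gives $M$.

\medskip
\emph{Fact 2.} If $a,b,c,d\in\Ci$ are in cyclic order, then for each $v$ the point $(a,b,c)_v$ is uniformly close to $(a,b,d)_v$ or to $(b,c,d)_v$.

To see this, use the upper half plane with $b=\infty$, $d=0$, $a=-s$ and $c=t$, where $s,t>0$. The first alternative holds if $s\ge t$, and the second if $t\ge s$.

\medskip
\emph{Fact 3.} A nonelementary hyperbolic group acts minimally on its boundary, with finite kernel. It acts properly discontinuously and cocompactly on the triples of distinct boundary points. An element of infinite order has distinct attracting and repelling points, and the attracting points are dense. If $o$ is a base point, $g_no\to z'$ and $g_n^{-1}o\to z$, then $g_n^{-1}z''\to z$ for every boundary point $z''\ne z'$. Two quasi-isometric embeddings of the group into a hyperbolic group are a bounded distance apart if they have the same boundary map.

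\bigskip
\noindent\textbf{The Cannon--Thurston map} (See \cite{CT} and \cite{MitraTrees}.)

Mitra proved that in a hyperbolic tree of hyperbolic spaces, with uniformly quasi-isometrically embedded edge spaces, the inclusion of a vertex space extends continuously to the boundary. In our setting this reads as follows.

\begin{theorem}[\cite{MitraTrees}]
The inclusion $X_v\to X$ extends to a continuous map $X_v\cup\Ci\to X\cup Z$.
\end{theorem}

Let $\kappa:\Ci\to Z$ be the boundary map. It does not depend on $v$, because $f_{vw}$ moves points a bounded distance. So it is $G$-equivariant, and it is onto by minimality.

We also need Mitra's ladders. For distinct $x,y\in\Ci$, let $L(x,y)$ be the union, over all $v$, of the geodesics of $X_v$ from $x$ to $y$. Nearest point projection in each plane defines a retraction $\bigcup_vX_v\to L(x,y)$. It is coarsely Lipschitz for $d$, since quasi-isometries of the hyperbolic plane coarsely commute with projection to geodesics. A coarsely Lipschitz retract of a hyperbolic space is quasiconvex, so $L(x,y)$ is uniformly quasiconvex in $X$.

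\section{Main Theorem}

We first describe the identifications made by $\kappa$. Then we lift the homeomorphisms of $Z$ to $\Ci$, and prove a compactness property of the lifts.

\subsection{The leaves of the Cannon--Thurston map}

A \emph{class} is a fiber of $\kappa$ with at least two points. A \emph{leaf} is a pair of distinct points in one class. The set $\Lambda$ of leaves is closed in the space of pairs of distinct points of $\Ci$. Let $\Ci_0$ be the set of points which lie in no class.

This subsection belongs to the theory of ending laminations, developed in \cite{MitraEnd} for normal subgroups and in \cite{KS} for trees of spaces. We prove the statements in the form in which they will be used.

\begin{lemma}\label{label}
For each class $\kappa^{-1}(z)$ there is a unique $\xi\in\partial T$ such that $z=\tau_\xi$ for some $\tau\in\Theta$. Moreover $z=(x,y,t)_\xi$ for every leaf $(x,y)$ in the class and every $t\ne x,y$. The map $e:\Lambda\to\partial T$ given by $e(x,y)=\xi$ is continuous and equivariant.
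\end{lemma}

We call $\xi$ the \emph{label} of the class and of its leaves, and speak of $\xi$-classes and $\xi$-leaves. Put $\Lambda_\xi=e^{-1}(\xi)$.

\begin{proof}
Let $\tau=(x,y,t)$ and $L=L(x,y)$. In each $X_v$, let $o_v$ be the projection of $t$ to the geodesic from $x$ to $y$. It is uniformly close to $\tau_v$. Call a point of this geodesic \emph{left} if it is on the ray from $o_v$ to $x$, and \emph{right} otherwise.

In one fixed plane, choose left points $a_n\to x$ and right points $b_n\to y$. In $X\cup Z$ both sequences converge to $z$, so the geodesics $[a_n,b_n]$ of $X$ converge to $z$. By quasiconvexity there is a chain in $L$ from $a_n$ to $b_n$, with uniformly bounded steps, which stays uniformly close to $[a_n,b_n]$. It contains a left point $c\in X_v$ followed by a right point $c'\in X_w$.

The distance from $v$ to $w$ is uniformly bounded. So $f_{vw}(c)$ is uniformly close in $X_w$ both to $c'$ and to the ray from $o_w$ to $x$. Hence $c'$ is uniformly close to $o_w$. We obtain vertices $w_n$ with $\tau_{w_n}\to z$. A subsequence of $w_n$ converges to an end $\xi$, and then $z=\tau_\xi$. By Fact 1, $\xi$ is determined by $z$.

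Equivariance is clear. Suppose leaves $(x_n,y_n)$ converge to the leaf $(x,y)$, and their labels $\xi_n$ converge to $\xi$. Then $\kappa(x)=\lim(x_n,y_n,t)_{\xi_n}=(x,y,t)_\xi$ by Fact 1, so $e(x,y)=\xi$. Since $\partial T$ is compact, $e$ is continuous.
\end{proof}

\begin{lemma}\label{classes}
The following hold.
\begin{enumerate}
\item Every class is finite.
\item Two linked leaves with the same label lie in the same class.
\item For all $\tau\in\Theta$ and $\xi\in\partial T$, the set $\kappa^{-1}(\tau_\xi)$ is a $\xi$-class, and it meets each of the three closed arcs into which $\tau$ cuts $\Ci$.
\item Both $\Ci_0$ and $\Ci-\Ci_0$ are dense in $\Ci$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $N\ge3$ points in a $\xi$-class. By Lemma \ref{label}, all triples $\tau$ of these points have the same $\tau_\xi$. By Fact 1 there is a vertex $v$ such that all their centers are within $M$ of one point of $X_v$. Seen from that point, the $N$ points are separated by angles bounded below in terms of $M$. This bounds $N$.

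(2) Let $(a,c)$ and $(b,d)$ be linked $\xi$-leaves. Then $(a,b,c)_\xi=\kappa(a)$, while $(a,b,d)_\xi=(b,c,d)_\xi=\kappa(b)$. Fact 2 gives $\kappa(a)=\kappa(b)$.

(3) Let $I$ be one of the three arcs, and let $v_n$ be vertices tending to $\xi$. Pass to a subsequence and choose $g_n\in G$ so that $g_nv_n$ is a fixed vertex and $g_n\tau$ converges in $\Theta$. For large $n$, the arcs $g_nI$ contain a common nondegenerate arc $I_0$. The points $g_n(\tau_{v_n})$ are bounded in $X$, so $g_n^{-1}o\to\tau_\xi$ for a base point $o\in X$. We may assume that $g_no$ converges to some $z'\in Z$.

By (1) there is $t\in I_0$ with $\kappa(t)\ne z'$. Fact 3 gives $\kappa(g_n^{-1}t)\to\tau_\xi$. As $g_n^{-1}t\in I$ and $I$ is compact, $\tau_\xi\in\kappa(I)$. No point lies in all three arcs, so $\kappa^{-1}(\tau_\xi)$ is a class, and its label is $\xi$.

(4) By (3), every nondegenerate arc meets a class. Now let $g\in G_v$ have infinite order, with attracting and repelling points $x^+,x^-\in\Ci$. Then $\kappa(x^+)$ and $\kappa(x^-)$ are the attracting and repelling points of $g$ in $Z$, so they are distinct. If $y\ne x^+$ and $\kappa(y)=\kappa(x^+)$, then
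$$\kappa(x^-)=\lim\kappa(g^{-n}y)=\kappa(x^+),$$
which is false. So $x^+\in\Ci_0$, and these points are dense.
\end{proof}

\begin{lemma}\label{approx}
The following hold.
\begin{enumerate}
\item Let $E\subset\partial T$ be compact, and suppose $x\in\Ci$ lies in no class with label in $E$. Every open arc $N$ about $x$ contains the closure of an open arc $N'$ about $x$ with this property: for each $\xi\in E$, some $\xi$-leaf has one point in each component of $N-N'$.
\item Let $(x,y)$ be a $\xi$-leaf, and let $I$ be an open arc with endpoints $x,y$ which misses its class. Then $(x,y)$ is a limit of $\xi$-leaves with both points in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take an arc $[a,b]\subset N$ with $x$ in its interior, and put $\tau=(a,x,b)$. The compact set $\{\tau_\xi\mid\xi\in E\}$ does not contain $\kappa(x)$. Choose $N'\subset(a,b)$ so that $\kappa(N')$ misses this set. For $\xi\in E$, the class $\kappa^{-1}(\tau_\xi)$ misses $N'$, and meets both $[a,x]$ and $[x,b]$ by Lemma \ref{classes}(3).

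(2) Take $s,t\in I$ in the order $x,s,t,y$, and a point $u\notin\overline I$. The class $\kappa^{-1}((s,t,u)_\xi)$ meets $[s,t]$, so it is not the class of $(x,y)$. By Lemma \ref{classes}(2) it is contained in $I$. It meets the other two arcs of the triple, so it has a point in $(x,s]$ and a point in $[t,y)$. Now let $s\to x$ and $t\to y$.
\end{proof}

\subsection{Lifting homeomorphisms to the circle}

Let $U\subset Z$ be open. A finite set $P\subset U$ is \emph{negligible in $U$} if, for every continuous map $f:Z-P\to\R/\Z$, the restriction of $f$ to $Z-U$ lifts to a continuous map $Z-U\to\R$. This notion depends only on the topology of $Z$. The next two lemmas compare it with the map $\kappa$.

\begin{lemma}\label{neg}
Let $P\subset U$ be finite. If an open arc $I$ satisfies $\kappa^{-1}(P)\subset I\subset\kappa^{-1}(U)$, then $P$ is negligible in $U$.
\end{lemma}

\begin{proof}
Identify $J=\Ci-I$ with a closed interval. We have $Z-U\subset\kappa(J)\subset Z-P$. Given $f:Z-P\to\R/\Z$, lift $f\circ\kappa|_J$ to a continuous function $\varphi:J\to\R$. For every leaf $(x,y)$ in $J$, the number $\varphi(x)-\varphi(y)$ is an integer. It is enough to show that it is zero, for then $\varphi$ descends to a continuous lift of $f$ on $\kappa(J)$.

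Suppose that it is nonzero for some leaf, with label $\xi$. The $\xi$-leaves $(x,y)$ in $J$ with $x<y$ and $|\varphi(x)-\varphi(y)|\ge1$ form a nonempty compact set. Choose one for which $y-x$ is least. Its class has no point $t$ with $x<t<y$, since minimality would give $\varphi(x)=\varphi(t)=\varphi(y)$. By Lemma \ref{approx}(2), it is a limit of shorter $\xi$-leaves $(x_n,y_n)$ in $J$. These satisfy $\varphi(x_n)=\varphi(y_n)$. Hence $\varphi(x)=\varphi(y)$, a contradiction.
\end{proof}

The following lemma is the first place where we use three ends.

\begin{lemma}\label{nonneg}
Let $z\in Z$, let $\kappa^{-1}(z)=\{x_1,\dots,x_r\}$, and let $\epsilon>0$. There are disjoint open arcs $I_j\ni x_j$ of diameter less than $\epsilon$, and an open neighborhood $U$ of $z$, such that if $P$ is negligible in $U$, then $\kappa^{-1}(P)$ is contained in a single $I_j$.
\end{lemma}

\begin{proof}
Choose disjoint open arcs $N_j\ni x_j$ of diameter less than $\epsilon$. We shall choose $I_j\subset N_j$ and put
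$$U=Z-\kappa\Bigl(\Ci-\bigcup_jI_j\Bigr).$$
This is an open neighborhood of $z$, and $\kappa^{-1}(U)\subset\bigcup_jI_j$. If $r=1$, take $I_1=N_1$.

Suppose $r\ge2$. Choose two distinct ends $\eta_0,\eta_1$, both different from the label of $\kappa^{-1}(z)$. Choose a continuous function $\nu:\partial T\to\{0,1\}$ with $\nu(\eta_i)=i$. Let $I_j$ be the arc given by Lemma \ref{approx}(1) for $x_j$, $N_j$ and $E=\{\eta_0,\eta_1\}$.

Let $P\subset U$ be finite, and suppose that $\kappa^{-1}(P)$ meets two of the arcs, say in $p\in I_1$ and $q\in I_2$. We show that $P$ is not negligible in $U$.

Step 1: we define an integer cocycle. Let $\chi$ be the characteristic function of one component of $\Ci-\{p,q\}$. On the set
$$R=\{(x,y)\in\Ci\times\Ci\mid\kappa(x)=\kappa(y)\notin P\}$$
define $\omega(x,x)=0$, and for $x\ne y$,
$$\omega(x,y)=\nu(e(x,y))\,(\chi(x)-\chi(y)).$$
All leaves of a class have the same label, so $\omega(x,y)+\omega(y,t)=\omega(x,t)$. The function $\omega$ is locally constant on $R$. Off the diagonal this follows from the continuity of $e$. Near a point of the diagonal it holds because $\chi(x)=\chi(y)$ there.

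Step 2: we find a continuous function $\varphi:\Ci-\kappa^{-1}(P)\to\R$ with
\begin{equation}\label{cob}
\varphi(x)-\varphi(y)=\omega(x,y)\qquad\text{for all }(x,y)\in R.
\end{equation}
Let $z'\in Z-P$ have fiber $\{y_1,\dots,y_s\}$. Choose disjoint open neighborhoods $O_k$ of the $y_k$ such that $\omega$ is constant on each $R\cap(O_k\times O_l)$. Since $\kappa$ is a closed map, $z'$ has an open neighborhood $W\subset Z-P$ with $\kappa^{-1}(W)\subset\bigcup_kO_k$. Let $\varphi_W$ be the function on $\kappa^{-1}(W)$ which equals $\omega(y_k,y_1)$ on $O_k$. It satisfies (\ref{cob}) over $W$.

Take a locally finite partition of unity $\{\rho_W\}$ on $Z-P$, subordinate to these sets. Then $\varphi=\sum_W(\rho_W\circ\kappa)\varphi_W$ satisfies (\ref{cob}). As $\omega$ has integer values, $\varphi$ descends to a continuous map $f:Z-P\to\R/\Z$.

Step 3: suppose that $f$ has a continuous lift $\widetilde f$ on $Z-U$. Then $m=\varphi-\widetilde f\circ\kappa$ is a continuous integer valued function on $\Ci-\bigcup_jI_j$. So it is constant on each of the two components of $N_1-I_1$. For $i=0,1$, take an $\eta_i$-leaf $(a_i,b_i)$ with $a_i$ in the first component and $b_i$ in the second. The arc of $N_1$ from $a_i$ to $b_i$ contains $p$ but not $q$. Therefore
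$$|m(a_i)-m(b_i)|=|\omega(a_i,b_i)|=\nu(\eta_i)=i.$$
The left side does not depend on $i$, which is a contradiction.
\end{proof}

Let $\A$ be the group of homeomorphisms of $\Ci$ which map $\Lambda$ onto itself, with the topology of uniform convergence. It is a closed subgroup of $\Homeo(\Ci)$. Since $\kappa$ is a quotient map, every element of $\A$ descends to a homeomorphism of $Z$.

\begin{proposition}\label{lift}
The homomorphism $\A\to\Homeo(Z)$ is bijective.
\end{proposition}

\begin{proof}
A continuous map $h:\Ci\to\Ci$ with $\kappa h=\kappa$ fixes the dense set $\Ci_0$ pointwise, so it is the identity. This proves injectivity.

Let $\Phi\in\Homeo(Z)$. For each $y\in\Ci_0$, choose a point $h_0(y)\in\kappa^{-1}(\Phi\kappa(y))$. Fix $x\in\Ci$ and $\epsilon>0$. Apply Lemma \ref{nonneg} to $z=\Phi\kappa(x)$, obtaining $U$ and the arcs $I_j$. Choose an open arc $I$ about $x$ with $\Phi\kappa(I)\subset U$.

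If $y,y'\in I\cap\Ci_0$, then the set $P=\{\kappa(y),\kappa(y')\}$ has preimage $\{y,y'\}$. By Lemma \ref{neg}, $P$ is negligible in $\Phi^{-1}(U)$. Hence $\Phi(P)$ is negligible in $U$, and $h_0(y),h_0(y')$ lie in the same $I_j$. Thus $h_0(I\cap\Ci_0)$ has diameter at most $\epsilon$.

Since $x$ and $\epsilon$ were arbitrary, $h_0$ extends to a continuous map $h:\Ci\to\Ci$, and $\kappa h=\Phi\kappa$. In the same way $\Phi^{-1}$ has a continuous lift $h'$. By the first paragraph, $hh'$ and $h'h$ are the identity. So $h\in\A$, and $h$ descends to $\Phi$.
\end{proof}

\subsection{Compactness from three laminations}

\begin{lemma}\label{permute}
Each $h\in\A$ induces a permutation $\xi\mapsto h\xi$ of $\partial T$ such that $h(\Lambda_\xi)=\Lambda_{h\xi}$.
\end{lemma}

\begin{proof}
Fix $\xi$. For $\tau\in\Theta$, let $\ell(\tau)$ be the label of the class $h(\kappa^{-1}(\tau_\xi))$. We claim that $\ell$ is continuous.

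Let $\tau^n\to\tau$. By Lemma \ref{classes}(3), we can choose a point of $\kappa^{-1}(\tau^n_\xi)$ in each of the three arcs of $\tau^n$. Every subsequence has a further subsequence along which these three points converge. The limits lie in $\kappa^{-1}(\tau_\xi)$, one in each arc of $\tau$, so they are not all equal. Along this subsequence, leaves of $\kappa^{-1}(\tau^n_\xi)$ therefore converge to a leaf of $\kappa^{-1}(\tau_\xi)$. Applying $h$ and then $e$ proves the claim.

The space of positively oriented triples is connected and $\partial T$ is totally disconnected, so $\ell$ is constant on this space. By Lemma \ref{label}, every $\xi$-class comes from such a triple. Hence $h(\Lambda_\xi)$ lies in a single $\Lambda_\eta$. The same is true for $h^{-1}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{apart}
For each vertex $w$ there is $\delta>0$ with the following property. If two leaves have labels in different branches at $w$, and span disjoint geodesics in $X_w$, then these geodesics are at distance at least $\delta$.
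\end{lemma}

\begin{proof}
Suppose not. Then there are two different branches $E,E'$ at $w$, and disjoint geodesics $l_n,l_n'$ with labels in $E,E'$, such that $d_w(l_n,l_n')\to0$. The subgroup of $G_w$ which fixes all edges at $w$ has finite index. It is cocompact on $X_w$ and preserves $E$ and $E'$. Translating by this subgroup and passing to a subsequence, we may assume that $l_n$ and $l_n'$ converge to geodesics with a common point. The limits cannot cross transversely, so they are equal. By the continuity of $e$, this leaf has its label in both $E$ and $E'$, which is impossible.
\end{proof}

For vertices $v,w$ and a compact set $C\subset\Theta$, let $\A(v,w,C)$ be the set of $h\in\A$ such that
\begin{itemize}
\item $h$ takes some three ends in distinct branches at $v$ to ends in distinct branches at $w$, and
\item $hC\cap C\ne\varnothing$.
\end{itemize}

\begin{proposition}\label{compact}
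The set $\A(v,w,C)$ has compact closure in $\A$.
\end{proposition}

\begin{proof}
The inverses of its elements form $\A(w,v,C)$. By the Arzel\`a--Ascoli theorem, it is therefore enough to prove that every set of this kind is equicontinuous.

Suppose not. Then there are $h_n\in\A(v,w,C)$, and closed arcs $I_n$ shrinking to a point $x$, such that the diameters of the $h_nI_n$ are bounded away from zero. After passing to a subsequence, we have the following data.
\begin{itemize}
\item Triples $\tau^n\in C$ with $h_n\tau^n\in C$, converging to a triple $\tau$.
\item Distinct branches $E_1,E_2,E_3$ at $v$, distinct branches $E'_1,E'_2,E'_3$ at $w$, and ends $\xi_i^n\in E_i$ with $h_n\xi^n_i\in E_i'$.
\end{itemize}

Choose a closed arc $J$ which misses $x$ and has two points of $\tau$ in its interior. For large $n$, the arc $h_nJ$ contains two points of $h_n\tau^n$, so its diameter is also bounded away from zero. Hence there are geodesics $\alpha_n,\beta_n$ in $X_w$, with both endpoints in $h_nI_n$ and in $h_nJ$ respectively, which meet a fixed compact set. In particular
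\begin{equation}\label{bounded}
d_w(\alpha_n,\beta_n)\le D
\end{equation}
for some $D$ independent of $n$.

The point $x$ lies in at most one class. After renumbering, it lies in no class with label in $E=E_1\cup E_2$. Fix an integer $k$. Start with an open arc $N_0$ about $x$ which misses $J$, and apply Lemma \ref{approx}(1) repeatedly to get arcs $N_0\supset N_1\supset\dots\supset N_k$ about $x$. Take $n$ so large that $I_n\subset N_k$. For $1\le j\le k$, choose a leaf $l_j$ with one point in each component of $N_{j-1}-N_j$, whose label is $\xi_1^n$ for odd $j$ and $\xi_2^n$ for even $j$.

The leaves $h_nl_1,\dots,h_nl_k$ span disjoint nested geodesics in $X_w$, each of which separates $\alpha_n$ from $\beta_n$. Their labels lie alternately in $E_1'$ and $E_2'$. Lemma \ref{apart} gives $d_w(\alpha_n,\beta_n)\ge(k-1)\delta$. For large $k$ this contradicts (\ref{bounded}).
\end{proof}

\subsection{Proof of the main theorem}

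\begin{proof}[Proof of Theorem \ref{main}]
The kernel of the action of $G$ on $Z$ is finite, so it lies in a vertex stabilizer. It acts trivially on $\Ci$ by Proposition \ref{lift}, and hence it is trivial. We may now regard $G$ as a subgroup of $\A$, and by Proposition \ref{lift} we must show that its index is finite.

Fix a triple $\tau\in\Theta$, a vertex $v$, and ends $\xi_1,\xi_2,\xi_3$ in distinct branches at $v$. Let $w_1,\dots,w_s$ represent the $G$-orbits of vertices. Choose a compact neighborhood $C$ of $\tau$ which meets every $G_{w_j}$-orbit in $\Theta$, for every $j$.

Step 1: $\A$ is locally compact. Choose a $\xi_i$-leaf $l_i$ for $i=1,2,3$. If $h\in\A$ is close to the identity, then $h\tau\in C$, and $h\xi_i=e(hl_i)$ is in the same branch at $v$ as $\xi_i$. So $\A(v,v,C)$ is a neighborhood of the identity. Its closure is compact by Proposition \ref{compact}.

Step 2: $\A$ is discrete. Let $x\in\Ci-\Ci_0$. The orbit of $x$ under the identity component of $\A$ is connected and misses the dense set $\Ci_0$, so it is a point. Since $\Ci-\Ci_0$ is dense, the identity component is trivial. By van Dantzig's theorem, the totally disconnected locally compact group $\A$ has a compact open subgroup $K$. Averaging Lebesgue measure over $K$ gives a $K$-invariant probability measure on $\Ci$ with full support and no atoms. So $K$ is conjugate in $\Homeo(\Ci)$ to a closed subgroup of $O(2)$. Being totally disconnected, $K$ is finite. Thus $\A$ is discrete.

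Step 3: the index is finite. Let $h\in\A$. The ends $h\xi_1,h\xi_2,h\xi_3$ lie in distinct branches at some vertex. Choose $g\in G$ which takes this vertex to some $w_j$. After multiplying $g$ on the left by an element of $G_{w_j}$, we also have $gh\tau\in C$. Then $gh\in\A(v,w_j,C)$. Each of these $s$ sets is finite, by Proposition \ref{compact} and Step 2. So there are only finitely many cosets $Gh$.
\end{proof}

\subsection{Reformulation of Theorem \ref{main}}

The theorem can be stated in the form of Mostow rigidity, with a homeomorphism of boundaries as the only input.

\begin{theorem}\label{reform}
Let $G$ be as in Theorem \ref{main}, let $H$ be any hyperbolic group, and let $\Phi:\partial H\to\partial G$ be a homeomorphism. Then $\Phi$ is the boundary map of a homomorphism $\theta:H_0\to G$, where $H_0$ has finite index in $H$, the image of $\theta$ has finite index in $G$, and the kernel of $\theta$ is a finite normal subgroup of $H$.
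\end{theorem}

\begin{proof}
Conjugating the action of $H$ by $\Phi$ gives a homomorphism $H\to\Homeo(Z)$ with finite kernel. By Theorem \ref{main} and Fact 3, the group $\Homeo(Z)$ acts properly discontinuously on the triples of distinct points of $Z$. The image of $H$ acts cocompactly on them, so it has finite index in $\Homeo(Z)$.

Let $H_0$ be the preimage of $G$, and let $\theta$ be the restricted homomorphism. Both $\Phi$ and $\partial\theta$ are $\theta$-equivariant homeomorphisms. So they agree on the attracting points of the infinite order elements of $H_0$, and these points are dense.
\end{proof}

\section{Applications}

Write $\operatorname{Comm}(G)$ for the abstract commensurator of $G$, and $\operatorname{QI}(G)$ for its quasi-isometry group. For surface-by-free groups, the parts of the next corollary which do not mention $\Homeo(\partial G)$ are due to Farb and Mosher \cite{FM}.

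\begin{corollary}
Let $G$ be as in Theorem \ref{main}. The natural homomorphisms
$$\operatorname{Comm}(G)\longrightarrow\operatorname{QI}(G)\longrightarrow\Homeo(\partial G)$$
are isomorphisms. If a finitely generated group $H$ is quasi-isometric to $G$, then the quotient of $H$ by some finite normal subgroup is abstractly commensurate to $G$.
\end{corollary}

\begin{proof}
The second map is injective by Fact 3. If a commensuration $\theta$ induces the identity on $\partial G$, then $\theta(g)$ and $g$ act in the same way on $\partial G$, so $\theta(g)=g$. Hence the composite is injective. It is onto by Theorem \ref{reform} with $H=G$, where the kernel is trivial because the action is faithful.

A group quasi-isometric to $G$ is hyperbolic, with boundary homeomorphic to $\partial G$. So the last statement also follows from Theorem \ref{reform}.
\end{proof}

Next we pass from homeomorphisms to embeddings. The proof also gives a picture of $\partial G$: take a book of discs, with binding $\Ci$ and one page for each end $\xi$, and collapse the lamination $\Lambda_\xi$ in the page $\xi$. Below, $\check H^2$ is \v Cech cohomology with integer coefficients.

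\begin{theorem}\label{embed}
Let $G$ and $G'$ be fundamental groups of bushy hyperbolic graphs of surfaces.
\begin{enumerate}
\item $\check H^2(\partial G)\ne0$, but $\check H^2(Y)=0$ for every proper closed subset $Y\subset\partial G$. In particular $\partial G$ contains no $2$-sphere.
\item Every continuous injection $\partial G'\to\partial G$ is the boundary map of an isomorphism between finite index subgroups.
\item Every quasi-isometric embedding $G'\to G$ is at bounded distance from such an isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a vertex $v$, and view $\Delta=X_v\cup\Ci$ as the closed disc of the Klein model. Let $B$ be the quotient of $\Delta\times\partial T$ in which $\{x\}\times\partial T$ is collapsed to a point, for each $x\in\Ci$. This is a compact metrizable space of dimension two. We construct a map $Q:B\to Z$ which extends $\kappa$.

Say that $(a,\xi)\in\Delta\times\partial T$ is \emph{related} to $z\in Z$ if either $a\in\Ci$ and $\kappa(a)=z$, or $\kappa^{-1}(z)$ is a $\xi$-class whose convex hull contains $a$. This relation is closed. Indeed, suppose that $(a_n,\xi_n)$ is related to $z_n$, and that $(a_n,\xi_n,z_n)\to(a,\xi,z)$. Then $a$ lies in the hull of $\kappa^{-1}(z)$. If $a\in\Ci$, this means that $\kappa(a)=z$. Otherwise a subsequence of leaves of the classes $\kappa^{-1}(z_n)$ converges to a leaf of $\kappa^{-1}(z)$, whose label is then $\xi$.

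For fixed $\xi$, the hulls of the $\xi$-classes are disjoint by Lemma \ref{classes}(2), and their union meets $X_v$ in a nonempty closed set. They cover $X_v$. Otherwise, take an uncovered point $a$ and a nearest covered point $b$. Then $b$ lies on a side of a hull, and $a$ lies beyond that side. Lemma \ref{approx}(2) gives $\xi$-leaves which converge to that side from beyond it. These cross the open segment from $a$ to $b$, contrary to the choice of $b$.

So the relation is a function with closed graph, and it defines a continuous surjection $Q:B\to Z$. Each fiber of $Q$ is a point, a segment or a convex polygon. By the Vietoris--Begle theorem \cite{Spanier}, $\check H^2(Y)\cong\check H^2(Q^{-1}(Y))$ for every closed $Y\subset Z$. The space $\partial T$ retracts onto two of its points, so $B$ retracts onto a $2$-sphere. Hence $\check H^2(Z)\ne0$.

If $Y\ne Z$, choose $x\in\Ci$ with $\kappa(x)\notin Y$. Since $\partial T$ is compact, $x$ has an open half disc neighborhood $N$ in $\Delta$ such that $Q^{-1}(Y)$ lies in the image $B'$ of $(\Delta-N)\times\partial T$. The compact space $B'$ deformation retracts to the arc $\Ci-N$. As it has dimension two, the restriction $\check H^2(B')\to\check H^2(Q^{-1}(Y))$ is onto \cite{HW}. So $\check H^2(Y)=0$. Thus no proper closed subset of $Z$ is a $2$-sphere, and $Z$ itself is not one by Theorem \ref{main}. This proves (1).

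Applying (1) to both groups shows that a continuous injection $\partial G'\to\partial G$ is onto. Now (2) follows from Theorem \ref{reform}, since $G'$ acts faithfully on its boundary. A quasi-isometric embedding induces a continuous injection of boundaries, so (3) follows from (2) and Fact 3.
\end{proof}

\section{Examples whose boundaries are not homeomorphic}

In \cite[Section 5]{Min}, Min constructs a hyperbolic graph of surfaces $\mathcal G$ with one vertex and one edge. The vertex surface has genus two, the edge surface has genus three, and both attaching maps are double covers. It is proved there that $\pi_1(\mathcal G)$ is not abstractly commensurate to any surface-by-free group. The difference can already be seen in the topology of the boundary.

\begin{corollary}
The boundary of $\pi_1(\mathcal G)$ is not homeomorphic to the boundary of any hyperbolic surface-by-free group.
\end{corollary}

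\begin{proof}
The Bass--Serre tree of $\mathcal G$ has valence four, so $\mathcal G$ is bushy. A surface-by-free group has no nontrivial finite normal subgroup. By Theorem \ref{reform}, a homeomorphism between the boundaries would make the two groups abstractly commensurate.
\end{proof}

Finally we separate Mosher's groups from each other. We use two results on stretch factors. A pseudo-Anosov stretch factor on the closed orientable surface $S_g$ of genus $g\ge2$ has algebraic degree at most $6g-6$ \cite{Thurston}. On each $S_g$ there is a pseudo-Anosov homeomorphism $\phi_g$ whose stretch factor $\lambda_g$ is a Salem number of degree $2g$ \cite{Shin}. Since $\lambda_g$ is its own only conjugate of modulus greater than one, all its positive powers also have degree $2g$.

\begin{theorem}
The boundaries of the hyperbolic groups $\pi_1(S_g)\rtimes F_2$, with $g\ge2$, have infinitely many homeomorphism types.
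\end{theorem}

\begin{proof}
By \cite{Mosher}, there is a hyperbolic group $G_g=\pi_1(S_g)\rtimes F_2$ in which the first generator of $F_2$ acts by a positive power of $\phi_g$. Suppose that $\partial G_g$ and $\partial G_k$ are homeomorphic. By Theorem \ref{reform}, some group $H$ embeds with finite index in both $G_g$ and $G_k$. Let $N$ and $N'$ be its intersections with $\pi_1(S_g)$ and $\pi_1(S_k)$. Both are normal closed surface subgroups of $H$, with nonabelian free quotients.

We claim that $N=N'$. For $t\in H-N$, the group $M_t=\langle N,t\rangle$ is the fundamental group of a closed aspherical $3$-manifold. If $M_t\cap N'$ had infinite index in $N'$, it would be free. Then $M_t$ would be free-by-free, of cohomological dimension at most two, which is false. So the image of $N'$ in $H/N$ is virtually cyclic. It is also normal, and hence trivial. Thus $N'\subset N$, and the claim follows by symmetry.

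Choose $t\in H$ which is a positive power of the first generator of $F_2<G_g$. It acts on $N$ as a lift of a power of $\phi_g$, so as a pseudo-Anosov class with stretch factor $\lambda_g^m$ for some $m\ge1$. Since $N=N'$, this action is also a lift of a mapping class of $S_k$, which is then pseudo-Anosov with the same stretch factor. Therefore $2g\le6k-6$. So each homeomorphism type occurs for only finitely many of the groups $G_g$.
\end{proof}

\end{document}
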